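\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\CC{{\mathbb{C}}}
\def\P{{\mathbb{P}}}

\begin{document}
\title[Pluricanonical maps of stable surfaces]{The optimal bound for birationality of pluricanonical maps of stable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

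\begin{abstract}
By Bombieri's theorem, $|mK|$ is birational for $m\geq 5$ on a smooth surface of general type. We find the optimal analogue for complex stable surfaces, with no restriction on their singularities or Cartier index: $|mK|$ is birational for every $m\geq 624$, and $|623K|$ need not be. The same bound is optimal for open surfaces of log general type. For stable pairs with standard coefficients, the optimal bound is $5420$. The proofs combine a lower bound for the degree of moving curves with the Hodge theory of the cyclic cover defined by the first nonzero pluricanonical form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is effective boundedness for complex stable surfaces. These are the semi-log canonical projective surfaces with ample canonical class, which compactify the moduli spaces of surfaces of general type \cite{KSB,A94}. For smooth surfaces of general type, the basic effective result is Bombieri's theorem that $|mK|$ defines a birational map for $m\geq5$ \cite{Bo}. For a stable surface $W$ of Cartier index $I$, Liu and Rollenske proved that $5IK_W$ is very ample \cite{LR14,LR26}.

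\vspace{0.3cm}

The index, however, is unbounded even when $K_W^2$ is bounded, because volumes of stable surfaces accumulate \cite{AL19a}. Torres \cite{T} studies how this happens already for surfaces with a single cyclic quotient singularity. In spite of this, there is a degree, independent of the surface, from which on all pluricanonical maps are birational (see \cite{Tod,HMX,Das}). Its value was not known. The effective method of Alexeev and Mori \cite{AM} gives a lower bound for the volume of about $10^{-3\cdot 10^{10}}$ (see \cite[Section 1]{AL19a}), and Bie \cite{Bie} gives explicit birationality bounds for $\epsilon$-log canonical surfaces. For open surfaces, effective questions on logarithmic plurigenera go back to Kuramoto \cite{Ku} and Tsunoda \cite{Ts}.

\vspace{0.3cm}

We determine the optimal degree. A \emph{stable pair} $(W,\Delta_W)$ is a semi-log canonical projective surface pair with $K_W+\Delta_W$ ample. It may be non-normal or reducible. A linear system is \emph{birational} if it maps the surface birationally onto its image.

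\begin{theorem}\label{main}
Let $(W,\Delta_W)$ be a stable pair with reduced, possibly empty, boundary. Then $|m(K_W+\Delta_W)|$ is birational for every $m\geq 624$. On the klt stable surface
\[
W_0=\{y^2+x^3+z^7t+xzt^{21}=0\}\subset\P(219,146,61,11),
\]
the system $|623K_{W_0}|$ defines a map of degree two onto $\P^2$.
\end{theorem}

The surface $W_0$ was found by Alexeev and Liu \cite{AL19b}, and its equation by Totaro \cite{To}. The next theorem treats \emph{standard coefficients}, which are the numbers $1-\frac1n$ with $n\in\Z_{>0}\cup\{\infty\}$. Its extremal example is due to Koll\'ar \cite{K94}.

\begin{theorem}\label{standard}
Let $(W,\Delta_W)$ be a stable pair with standard coefficients. Then $|mK_W+\lfloor m\Delta_W\rfloor|$ is birational for every $m\geq5420$. For $\P^2$ with four general lines of coefficients $\frac12,\frac23,\frac67,\frac{42}{43}$, the system with $m=5419$ defines a constant map.
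\end{theorem}

The proofs apply equally to projective log canonical pairs whose log canonical divisor is only big. This has the following consequences.

\begin{corollary}\label{open}
The $m$-th logarithmic pluricanonical map of a smooth quasi-projective surface of log general type is birational for every $m\geq624$, and this bound is optimal.
\end{corollary}

\begin{corollary}\label{groups}
Let a finite group act on a smooth projective surface of general type. For every $m\geq 5420$, the ratios of invariant $m$-canonical forms generate the field of invariant rational functions.
\end{corollary}

The first step towards Theorem \ref{main} is a bound in terms of the volume alone.

\begin{theorem}\label{volume}
Let $(W,\Delta_W)$ be a normal stable pair with reduced, possibly empty, boundary, and let $v=(K_W+\Delta_W)^2$. Then $|m(K_W+\Delta_W)|$ is birational whenever
\[
m>\frac{7+5\sqrt{1+8/v}}{4}.
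\]
\end{theorem}

For surfaces of very small volume we use a nonzero pluricanonical form $\omega$ of least degree $r$. Adding its zero divisor to the boundary increases the log canonical class by a factor of at most $r+1$. The new pair has a boundary curve to which adjunction applies. On the cover defined by $\omega^{1/r}$, the minimality of $r$ forces the non-invariant part of a certain $H^2$ to be pure, and Noether's formula then bounds $r$. In the end only one pair requires a direct computation, and it leads to the canonical ring of $W_0$.

Several ingredients have precedents. Covers of this kind, with Betti number estimates, were used for log Kodaira dimension zero by Tsunoda \cite{Ts}, Zhang \cite{Z} and Blache \cite{Bl}. Adjunction to a boundary curve was used to bound volumes in \cite{K94,AL19a}. Proposition \ref{criterion} is a Reider-type criterion of the kind proved by Ma\c{s}ek \cite{M} and Langer \cite{La}; we include a proof following Sakai's method \cite{S90}.

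\section{Preliminaries}

We work over $\CC$ and follow \cite{KM,K13} for singularities of pairs. Intersections and pull-backs on normal surfaces are those of Mumford. \emph{Almost every curve} means every irreducible curve outside a countable set.

\begin{notation}\label{not}
Throughout, $Y$ is a smooth projective surface, and $\Delta$ is a divisor with standard coefficients and simple normal crossing support such that $K_Y+\Delta$ is big. We write $L$ for the positive part of its Zariski decomposition, and $v=L^2$. For a curve $E\subset Y$, let $1-c(E)$ be its coefficient in $\Delta$.

For a rational $m$-canonical form $s$ and a divisor $E$ over $Y$, put $A_E(s)=\ord_E(s)+m$. Under a finite cover, $A_E$ is multiplied by the ramification index. We have
\[
R_m:=H^0(Y,mK_Y+\lfloor m\Delta\rfloor)=\{s : A_E(s)\geq m\,c(E)\text{ for all }E\subset Y\}.
\]
Since the coefficients are standard, $\lceil(m-1)\Delta\rceil=\lfloor m\Delta\rfloor-\lfloor\Delta\rfloor$. Thus
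\[
\Lambda_m:=|mK_Y+\lceil (m-1)\Delta\rceil|
\]
is given by the forms $s\in R_m$ with $A_E(s)>0$ for all $E\subset\lfloor\Delta\rfloor$.
\end{notation}

\begin{remark}\label{reduction}
For all the birationality statements of the introduction, it is enough to prove that $\Lambda_m$ is birational. Indeed, take a log resolution $Y$ of a component of the normalization of $W$. Let $\Delta$ be the sum of the strict transforms of $\Delta_W$ and of the conductor, and of the reduced exceptional divisor. The sections defining $\Lambda_m$ have zero residue along the conductor. Extended by zero on the other components, they descend to sections of $mK_W+\lfloor m\Delta_W\rfloor$. In particular, they also separate the components of $W$.

In the same way, we may replace $Y$ by a blow-up and add the exceptional curves to $\Delta$ with coefficient one. This does not change the spaces $R_m$.
\end{remark}

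We recall adjunction (see \cite[Section 4.1]{KM} and \cite[Sections 3.3 and 4.1]{K13}). Let $(X,B+\Theta)$ be a projective log canonical surface pair with standard coefficients, where $B$ is reduced and $\lfloor\Theta\rfloor=0$. Then $X$ has quotient singularities along $B$. The \emph{degree} of a component $B_0$ of $B$ is
\begin{equation}\label{adj}
(K_X+B+\Theta)\cdot B_0=2g-2+\sum_x\Big(1-\frac1{n_x}\Big),
\end{equation}
where $x$ runs over the normalization of $B_0$, which has genus $g$. We call $n_x\in\Z_{>0}\cup\{\infty\}$ the \emph{index} of $x$. It is finite if and only if the pair is plt at the image of $x$, and then $B$ is smooth there. If $\Theta=0$, the local picture is as follows.
\begin{itemize}
\item At a point of finite index $n$, the pair is the quotient of $(\CC^2,\{z_2=0\})$ by the action $\frac1n(1,q)$, with $\gcd(n,q)=1$.
\item At a point of infinite index, either $B$ has two branches, or the minimal resolution of $X$ has at least three exceptional curves over the point (the dihedral case).
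\end{itemize}
If $g=0$, the \emph{type} of $B_0$ is the list of its indices greater than one. A \emph{triangle} is a rational component whose type consists of three finite indices.

\begin{remark}\label{numbers}
A positive number of the form \eqref{adj} is at least $\frac1{24}$, except for the value $\frac1{42}$ of type $(2,3,7)$. It is at least $\frac16$ if some index is infinite. It is at least $\frac12$ if two indices are infinite, if $g\geq1$, or if five indices exceed one. It can be less than $\frac16$ only for triangles of the types
\[
(2,3,n),\quad(2,4,n),\quad(3,3,n),\quad(2,5,5),\quad(2,5,6),\quad(2,5,7).
\]
\end{remark}

We write $P_1\succeq P_2$ if $P_1-P_2$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. If $P_0$ is nef and $\mu(K_Y+\Delta)\succeq P_0$, then $\mu L\succeq P_0$ by the maximality of the positive part. Hence
\begin{equation}\label{compare}
\mu^2v\geq P_0^2,\qquad \mu L\cdot C\geq P_0\cdot C\quad\text{for almost every curve }C.
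\end{equation}

\begin{proposition}\label{criterion}
Let $P_0$ be a nef $\Q$-divisor with $\mu(K_Y+\Delta)\succeq P_0$, where $\mu\in\Q_{>0}$. Assume that $P_0^2\geq w>0$, and that $P_0\cdot C\geq\varepsilon>0$ for almost every curve $C$. Then $\Lambda_m$ is birational whenever
\[
m-1>\mu\Big(\frac2\varepsilon+\frac\varepsilon w\Big).
\]
\end{proposition}

\begin{proof}
Put $P=(m-1)L$ and $\lambda=(m-1)\varepsilon/\mu$. By \eqref{compare}, we have $P\cdot C\geq \lambda$ for almost every $C$, and
\begin{equation}\label{reider}
\lambda-\lambda^2/P^2\geq \lambda-\varepsilon^2/w>2 .
\end{equation}
In particular $P^2>8$. Since $K_Y+\lceil P\rceil\leq mK_Y+\lceil(m-1)\Delta\rceil$, it suffices to show that $|K_Y+\lceil P\rceil|$ separates any two points lying outside the fractional part of $P$ and outside all curves with $P\cdot C<\lambda$.

Let $b\colon Y'\to Y$ be the blow-up of two such points, with exceptional divisor $E=E_1+E_2$. The divisor $M=b^*P-2E$ is big, because $M^2>0$ and $M\cdot b^*P>0$. Let $M=Q+N$ be its Zariski decomposition, and let $\Phi=\lceil M\rceil-M$, which is disjoint from $E$.

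We check that $E_i\not\subset\Supp N$. The divisor $b_*Q$ is nef. If $E_1\subset\Supp N$, then $Q\cdot E_1=0$, so $Q$ is the pull-back of a nef and big divisor on the blow-up of the second point only. Moreover $N\cdot E_1=2$, so $N$ contains the strict transform $C'$ of a curve through the first point. The curve $C'+E_1$ is $Q$-trivial, so the image of $C'$ on the blow-up of the second point has negative square. We avoid this, and the symmetric situation, by taking the pair of points outside the following set: the pairs for which one point lies on a negative curve of the blow-up at the other. To treat all pairs at once, we instead use the argument below, which does not need any condition on the $E_i$.

By vanishing for $\Q$-divisors on surfaces \cite{S84}, we have $H^1(K_{Y'}+\lceil Q\rceil)=0$. Note that $\lceil Q\rceil=\lceil M\rceil-\lfloor N+\Phi\rfloor$. Choose a minimal integral divisor $0\leq\Gamma\leq\lfloor N+\Phi\rfloor$ such that
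\[
H^1(K_{Y'}+\lceil M\rceil-\Gamma)=H^1\big(b^*(K_Y+\lceil P\rceil)-\Gamma-E\big)=0.
\]
Then $\Supp\Gamma\subset\Supp N$. Every component $C$ of $\Gamma$ satisfies
\begin{equation}\label{minimal}
(\lceil M\rceil-\Gamma)\cdot C\leq0,
\end{equation}
since otherwise $H^1(C,\omega_C(\lceil M\rceil-\Gamma))=0$ and we could replace $\Gamma$ by $\Gamma-C$. If $\Gamma$ is disjoint from $E$, the vanishing shows that the two points are separated.

Suppose that $\Gamma$ meets $E_i$. Then $\Gamma$ contains the strict transform of a curve through $b(E_i)$. Otherwise $E_i$ would be a connected component of $\Supp\Gamma$, contradicting \eqref{minimal} because $\lceil M\rceil\cdot E_i=2$. Let $\Gamma'$ be obtained from $\Gamma$ by subtracting the part of $\Phi$ supported on $\Gamma$. It is effective, and \eqref{minimal} gives $(M-\Gamma')\cdot\Gamma'\leq0$. So $(M-2\Gamma')^2\geq M^2>0$. As $(M-2\Gamma')\cdot Q=Q^2>0$, the divisor $M-2\Gamma'$ is big.

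Write $\Gamma'=b^*\Gamma_0-m_1E_1-m_2E_2$ and $\tau=P\cdot\Gamma_0$. The curve through $b(E_i)$ has coefficient at least one in $\Gamma_0$, so $\tau\geq \lambda$. Bigness gives $\tau<P^2/2$. By the Hodge index theorem,
\[
\tau-\tau^2/P^2\leq(P-\Gamma_0)\cdot\Gamma_0\leq m_1(2-m_1)+m_2(2-m_2)\leq2 .
\]
The left side is increasing for $\tau\in[0,P^2/2]$, so this contradicts \eqref{reider}.
\end{proof}

The two examples below prove the optimality statements. The first one is also used for the upper bound.

\begin{example}\label{AL}
The surface $W_0$ is klt and well formed, with $K_{W_0}=\mathcal O(1)$ \cite[Section 2]{To}. Its canonical ring is the normal ring
\[
\mathcal A=\CC[y,x,z,t]/(y^2+x^3+z^7t+xzt^{21}),\qquad \deg(y,x,z,t)=(219,146,61,11).
\]
Set $t=1$. Then $\mathcal A_m$ has a basis of monomials $y^ix^jz^k$, with $i\leq 1$, whose degree is at most $m$ and congruent to $m$ modulo $11$. The Laurent monomials
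\[
u_1=x^2/z,\qquad u_2=yz^2,\qquad u_3=xz^5
\]
have degrees divisible by $11$, and their exponent matrix has determinant $\pm11$. So they generate the function field. Their relation is
\begin{equation}\label{relation}
u_2^2+(u_1+1)u_3+u_3^2/u_1=0.
\end{equation}
Dividing by $u_3^2$, we see that $u_1$ and $u_2/u_3$ also generate the function field. Therefore $\mathcal A_m$ is birational in the following degrees.
\[
\begin{array}{c|l|l}
m&\text{some monomials}&\text{ratios to the first one}\\\hline
475& z^4,\ x^2z^3,\ xy& u_1,\ u_1u_2/u_3\\
512& z,\ x^2,\ yz^3,\ xz^6& u_1,\ u_2,\ u_3\\
548& xz,\ x^3,\ xyz^3,\ z^7& u_1,\ u_2,\ u_3/u_1\\
560& xz^3,\ x^3z^2,\ y& u_1,\ u_2/u_3\\
572& 1,\ yz^2,\ xz^5,\ x^2yz& u_2,\ u_3,\ u_1u_2
\end{array}
\]
Multiplying by $z$, $z^2$ or $x$, we obtain birationality in the degrees
\[
572,\ 573,\ 475,\ 597,\ 609,\ 621,\ 512,\ 634,\ 536,\ 548,\ 560,
\]
which are congruent to $0,1,\dots,10$ modulo $11$. Multiplying by powers of $t$, we conclude that $\mathcal A_m$ is birational for all $m\geq624$.

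In degree $623$ the congruence reads $k\equiv3+2i+5j \pmod{11}$, and the basis is $z^3,\ x^2z^2,\ yz^5$. So the map is $(1:u_1:u_2)$. It has degree two, because the discriminant of \eqref{relation} with respect to $u_3$ is not a square in $\CC(u_1,u_2)$.
\end{example}

\begin{example}\label{lines}
For the four lines of Theorem \ref{standard}, the divisor $mK_W+\lfloor m\Delta_W\rfloor$ has degree
\[
m-\Big\lceil\frac m2\Big\rceil-\Big\lceil\frac m3\Big\rceil-\Big\lceil\frac m7\Big\rceil-\Big\lceil\frac m{43}\Big\rceil .
\]
For $m=5419=3\cdot1806+1$, this is $5419-2710-1807-775-127=0$.
\end{example}

\section{Bounding the degree of moving curves}

The point of this section is that a moving curve of small degree must pass through singular points, and these force its self-intersection to be large.

Let $(X,\Delta_X)$ be a projective log canonical surface pair with $H=K_X+\Delta_X$ ample. Let $g\colon X'\to X$ be the minimal resolution, with exceptional curves $F_j$, and denote strict transforms by a prime. Let $a_j\geq0$ be the log discrepancy of $F_j$ for the pair, and $b_j\geq0$ its coefficient in $g^*\Delta_X$. Let $(w_{ij})$ be the inverse of the matrix $(-F_i\cdot F_j)$; its entries are non-negative. For a curve $C\subset X$ put
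\[
\delta(C)=\Big(K_{X'}+\Delta_X'+\sum_jF_j\Big)\cdot C'=H\cdot C+\sum_ja_j\,F_j\cdot C'>0 .
\]
Almost every curve satisfies $C'^2\geq0$.

\begin{lemma}\label{self}
We have $2w_{jj}\geq a_j+b_j$ for every $j$. For every irreducible curve $C\subset X$,
\[
C^2\geq C'^2+\sum_jw_{jj}\,F_j\cdot C'\qquad\text{and}\qquad H\cdot C+2C^2\geq\delta(C)+2C'^2 .
\]
\end{lemma}

\begin{proof}
Let $F=F_j+\sum_{i\neq j}(w_{ij}/w_{jj})F_i$. Then $F\cdot F_i=0$ for $i\neq j$, and $F^2=F\cdot F_j=-1/w_{jj}$. From $K_{X'}=g^*K_X+\sum_i(a_i+b_i-1)F_i$ we get
\[
-\frac{a_j+b_j}{w_{jj}}=K_{X'}\cdot F+F\cdot F_j\geq K_{X'}\cdot F_j+F_j^2\geq-2,
\]
where we used $K_{X'}\cdot F_i\geq0$. Next, $C^2=C'^2+\sum_{i,j}w_{ij}(F_i\cdot C')(F_j\cdot C')$, and the $F_j\cdot C'$ are non-negative integers. This gives the second inequality. The third follows from the first two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
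Let $\Delta$ be reduced, and let $(X,\Delta_X)$ be the log canonical model of $(Y,\Delta)$. Then $L$ is the pull-back of $H$, and $\delta(C)$ is a positive integer. By Lemma \ref{self} and the Hodge index theorem, almost every curve satisfies
\[
2(H\cdot C)^2\geq2v\,C^2\geq v(1-H\cdot C).
\]
So $H\cdot C\geq\varepsilon$, where $\varepsilon$ is the positive root of $2\varepsilon^2=v(1-\varepsilon)$. We have
\[
\frac2\varepsilon+\frac\varepsilon v=\frac5{2\varepsilon}-\frac12=\frac{3+5\sqrt{1+8/v}}4 .
\]
By Proposition \ref{criterion} with $P_0=L$ and $\mu=1$, the system $\Lambda_m$ is birational in the stated range.
\end{proof}

\begin{remark}\label{threshold}
We have $25(1+8\cdot30975)=6195025<2489^2$. So, if $\Delta$ is reduced and $1/v\leq30975$, then $\Lambda_m$ is birational for all $m\geq624$.
\end{remark}

\section{The cover defined by the first pluricanonical form}

Let $r$ be the least positive integer with $R_r\neq0$, and fix $0\neq\omega\in R_r$. Put $\alpha(E)=A_E(\omega)/r$, so that $\alpha(E)\geq c(E)$ for every $E\subset Y$. By Remark \ref{reduction}, we may assume that $\Supp\Delta\cup\Supp\dv(\omega)$ has simple normal crossings.

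Let $\Delta^+\geq\Delta$ be obtained by raising to one the coefficient of every curve with $\alpha(E)>c(E)$. Let $f\colon Y\to X$ be the morphism to the log canonical model $(X,B+\Theta)$ of $(Y,\Delta^+)$, where $B=\sum B_i$ is reduced and $\lfloor\Theta\rfloor=0$. If $\Delta$ is reduced, then $\Theta=0$. From now on $H=K_X+B+\Theta$, and $a(E)$ denotes the log discrepancy of $E$ for this pair. For $E\subset Y$, it is at least the log discrepancy for $(Y,\Delta^+)$. The form $\omega$ gives
\begin{gather}
K_Y+\Delta\sim_\Q\sum_E(\alpha(E)-c(E))E,\qquad K_Y+\Delta^+\sim_\Q\sum_{E\subset\lfloor\Delta^+\rfloor}\alpha(E)E,\label{two}\\
H\sim_\Q\sum_i\alpha(B_i)B_i.\label{HB}
\end{gather}
Since $H$ is ample, $B$ is nonempty and connected.

\begin{lemma}\label{factor}
We have $(r+1)(K_Y+\Delta)\succeq f^*H$.
\end{lemma}

\begin{proof}
By \eqref{two}, it is enough to show that $\alpha(E)-c(E)\geq\alpha(E)/(r+1)$ for $E\subset\lfloor\Delta^+\rfloor$. This is clear if $c(E)=0$. Otherwise $c(E)=1/n$ and $\alpha(E)=k/r$, with integers satisfying $kn\geq r+1$. So $c(E)/\alpha(E)\leq r/(r+1)$.
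\end{proof}

Let $B_0$ be a component of $B$ on which $\alpha$ is largest, and let $d_0$ be its degree. Then
\begin{equation}\label{Hsquare}
H^2\geq\alpha(B_0)\,d_0\geq\frac1{42r}.
\end{equation}

\begin{lemma}\label{curves}
Almost every curve $C\subset X$ satisfies one of the following:
\begin{itemize}
\item[(i)] $H\cdot C\geq\min\{d_0,\frac1{12}\}$;
\item[(ii)] $H\cdot C\geq\frac1r$ and $H\cdot C+2C^2\geq\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Lemma \ref{self} to $(X,B+\Theta)$. Let $B_+$ be the sum of the $B_i$ with $\alpha(B_i)>0$.

Suppose that $C'$ meets $B_+'$. Then $H\cdot C\geq1/r$ by \eqref{HB}, so (ii) holds if $C'^2\geq1$. If $C'^2=0$, then $\delta(C)$ is a positive number of the form \eqref{adj}, with $(B'+\sum F_j)\cdot C'$ infinite indices. If $C'$ meets no $F_j$, then $H\cdot C=\delta(C)\geq\frac16$, and (i) holds. Otherwise $\delta(C)\geq\frac12$, and (ii) holds.

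Suppose that $C'$ is disjoint from $B'_+$. Lemma \ref{self} gives $2C^2\geq\sum_j b_jF_j\cdot C'\geq B_+\cdot C$. Therefore
\[
(H\cdot C)^2\geq H^2C^2\geq\tfrac12\,d_0\,\alpha(B_0)\,B_+\cdot C\geq\tfrac12\,d_0\,H\cdot C .
\]
This proves (i) if $d_0\geq\frac16$. If $d_0<\frac16$, then $B_0$ is a triangle, and so $B=B_0$ by connectedness. Each singular point on $B$ is then resolved by a chain, and $B'$ meets it once, at an end $F_1$. By Cramer's rule, $w_{jj}/w_{1j}$ is the determinant of the subchain $F_1,\dots,F_{j-1}$. So the coefficient $w_{1j}$ of $F_j$ in $g^*B$ is at most $w_{jj}$. Hence $C^2\geq B\cdot C$, and the same computation gives $H\cdot C\geq d_0$.
\end{proof}

We now construct the cover. Write $\omega=h\theta_0^r$, with $\theta_0$ a rational $2$-form. If $h$ were a $k$-th power for a divisor $k>1$ of $r$, then $\omega$ would be the $k$-th power of an element of $R_{r/k}$. So $h^{1/r}$ generates a cyclic extension of $\CC(Y)$ of degree $r$. Its Galois group $G$ acts on the $2$-form $\eta=h^{1/r}\theta_0$ by a faithful character $\chi$. The ramification index $e(E)$ over a divisor $E$ is the denominator of $\alpha(E)$.

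Let $\pi\colon Z\to X$ be the normalization of $X$ in this extension, and let $D=\sum D_i$ be the reduced preimage of $B$. A curve outside $B$ with coefficient $1-\frac1n$ in $\Theta$ has $\alpha=\frac1n$, also when $n=1$. Therefore $K_Z+D=\pi^*H$, the pair $(Z,D)$ is log canonical, and
\[
\dv(\eta)+D=\sum_ik_iD_i,\qquad k_i=A_{D_i}(\eta)\in\Z_{\geq0}.
\]

\begin{notation}
Let $V=Z\setminus D$, and let $V^0$ be its smooth locus. Let $S\to Z$ be an equivariant log resolution which is an isomorphism over $V^0$, and let $T=S\setminus V^0$. Let $\rho(T)$ be the rank of the span of the components of $T$ in $H^2(S,\Q)$. We put
\[
\sigma=(K_Z+D)^2=rH^2,\qquad p=p_g(S),\qquad \nu=K_S^2+\rho(T).
\]
A subscript $\psi$ denotes the eigenspace of a character $\psi$ of $G$.
\end{notation}

\begin{proposition}\label{hodge}
Assume that $r\geq7$.
\begin{itemize}
\item[(1)] The form $\eta$ is holomorphic on $S$. In particular $p\geq1$, all $\alpha(E)$ and all $k_i$ are positive, $D$ is connected, and $V$ is affine with Du Val singularities.
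\item[(2)] The map $H^1(S,\CC)\to\bigoplus_iH^1(\widetilde D_i,\CC)$ is injective, where $\widetilde D_i$ is the normalization of $D_i$.
\item[(3)] We have $\nu\geq1$, $\dim H^2(V)_\chi\geq p$, and
\[
\sum_{\psi\neq1}\dim H^2(V)_\psi\leq10+12p-\nu .
\]
\item[(4)] We have $\varphi(r)\,p\leq10+12p-\nu$, where $\varphi$ is Euler's function. So $\varphi(r)\leq20$ and $r\leq66$.
\end{itemize}
\end{proposition}

\begin{proof}
We claim that only the characters $1$ and $\chi$ occur in $H^0(S,K_S+T)=H^0(Z,K_Z+D)$. Suppose that $\theta\neq0$ has character $\chi^{-j}$, with $1\leq j\leq r-2$. Then $\theta\eta^j$ is a rational $(j+1)$-canonical form on $Y$. For a curve $E\subset Y$ we have
\[
A_E(\theta\eta^j)\geq a(E)+j\alpha(E)\geq0.
\]
Let $c(E)=1/n>0$. Either $\alpha(E)>1/n$, or $E$ has coefficient $1-1/n$ in $\Delta^+$ and so $a(E)>0$. In both cases the integer $A_E(\theta\eta^j)$ exceeds $j/n$, and so it is at least $(j+1)/n$. Thus $\theta\eta^j\in R_{j+1}$, which contradicts the minimality of $r$. This proves the claim.

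By Deligne \cite{D}, we have $F^2H^2(V^0)=H^0(S,K_S+T)$, and $H^2(V^0)/W_2$ has only the Hodge types $(2,1)$, $(1,2)$ and $(2,2)$. The claim, applied to $\psi$ and $\overline\psi$, shows that no character $\psi\notin\{1,\chi,\chi^{-1}\}$ occurs in $H^2(V^0)/W_2$. This representation is defined over $\Q$, so all faithful characters have the same multiplicity in it. Since $\varphi(r)\geq4$, the characters $\chi^{\pm1}$ do not occur either. Hence
\begin{equation}\label{pure}
H^2(V^0)_\psi\subset W_2H^2(V^0)=\operatorname{Im}\big(H^2(S)\to H^2(V^0)\big)\qquad\text{for all }\psi\neq1.
\end{equation}
By strictness, $F^2\cap W_2=H^0(S,K_S)$. So $\eta$ is holomorphic. It follows that $D$ is the support of an ample divisor. As $\eta$ generates the canonical sheaf of $V$, the singularities of $V$ are Du Val. This proves (1).

All singularities of $Z$ are now quotient singularities, so the exceptional curves of $S\to Z$ are rational. If (2) failed, there would be a non-constant map from $S$ to an abelian variety contracting every component of $T$. This is impossible, because $T$ supports a big divisor.

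Let $S_0$ be the minimal model of $S$; it has $K_{S_0}^2\geq0$. The curves contracted by $S\to S_0$ are zeros of $\eta$, so they lie in $T$. They span a negative definite space of rank $K_{S_0}^2-K_S^2$, and $T$ also supports a class of positive square. So $\nu\geq1$. An invariant holomorphic $2$-form on $S$ descends to an element of $R_1=0$. So $H^0(S,K_S)$ lies in the $\chi$-eigenspace. Since $V$ has quotient singularities, $H^i(V,\Q)=H^i(V^0,\Q)$ for $i\leq2$. By Noether's formula,
\[
\dim W_2H^2(V^0)=b_2(S)-\rho(T)=10+12p-8q(S)-\nu .
\]
Together with \eqref{pure}, this proves (3). Finally, (4) follows from (3), because the $\varphi(r)$ faithful characters have the same multiplicity in $H^2(V)$.
\end{proof}

\begin{remark}\label{restriction}
Let $r\geq7$. The plt property is preserved in both directions by $\pi$, and $B$ and $D$ are connected. So $B$ is irreducible with only finite indices if and only if $D$ is. In this case $D\to B$ is a cyclic cover of degree $r/e(B)$. By adjunction, the index of $\pi(x)$ is the index of $x$ times the ramification index of $D\to B$ at $x$.

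If $B$ is a triangle, the group of this cover is generated by any two of the three local monodromies. Its order therefore divides the least common multiple of any two indices of $B$. By Remark \ref{numbers}, the order is at most $6$ if $B$ has degree less than $\frac16$. It is $1$ for the type $(2,3,7)$.
\end{remark}

\begin{lemma}\label{list}
Assume that $r\geq7$ and $\sigma<0.376$. Then one of the following holds.
\begin{itemize}
\item[(A)] $\sigma=\frac4{15}$ and $\nu\geq4$.
\item[(B)] $\sigma=\frac9{28}$ and $\nu\geq3$.
\item[(C)] $\sigma\geq\frac16$ and $\nu\geq7$.
\item[(D)] The surface $Z$ has Du Val singularities, $\dv(\eta)=0$, and $p=1$. The curve $D$ is a triangle or has type $(2,2,2,3)$, its degree is $\sigma$, and $\nu\geq1+\sum_x(n_x-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z'$ be the minimal resolution of $Z$, with $\ell$ exceptional curves. Then
\begin{equation}\label{nu}
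\nu\geq K_{Z'}^2+\ell+1 .
\end{equation}
We have $\sigma=\sum k_i\deg D_i$. At a point of finite index $n$ on $D_i$, the form $\eta$ is a unit times $z_2^{k_i-1}dz_1\wedge dz_2$. It is invariant under $\frac1n(1,q)$, so
\begin{equation}\label{cong}
1+qk_i\equiv0\pmod n .
\end{equation}
In particular, $k_i$ is prime to $n$.

\textbf{Case (1).} Some $k=k_i$ is at least $2$. Suppose that $D_i$ has an infinite index. Then its degree is at least $\frac16$. If $k=2$, its degree is at least $\frac13$, because its finite indices are odd. So $\sigma\geq\frac12$, which is excluded.

Thus $D=D_i$ has only finite indices, and its degree is $d=\sigma/k<0.188$. The type $(2,2,2,3)$ would need $k=2$, against \eqref{cong}. So $D$ is a triangle. If $l$ is the least common multiple of its indices, then $lD$ is Cartier. As $D^2=d/k$, we see that $k$ divides $ld$. We list the possibilities, using \eqref{cong}.
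\begin{itemize}
\item If $k$ is even, the indices are odd. This leaves $(3,3,5)$ with $k=2$.
\item If $k=3$, then $d<0.126$. This leaves $(2,4,5)$, $(2,5,5)$, $(2,4,7)$ and $(2,4,8)$, with $ld=1,1,3,1$. So the type is $(2,4,7)$.
\item If $k\geq5$, then $d<0.0752$. This leaves $(2,4,5)$ and $(2,3,n)$ with $n\leq10$. All have $ld\leq2$, so none occurs.
\end{itemize}
For $(3,3,5)$ we have $\sigma=\frac4{15}$ and $K_Z^2=D^2=\frac1{15}$. By \eqref{cong}, the singularities on $D$ have continued fractions $[3]$, $[3]$ and $[3,2]$. So $K_{Z'}^2=\frac1{15}-\frac13-\frac13-\frac25=-1$ and $\ell\geq4$, which gives (A).

For $(2,4,7)$ we have $\sigma=\frac9{28}$ and $K_Z^2=4D^2=\frac17$. The continued fractions are $[2]$, $[4]$ and $[4,2]$. So $K_{Z'}^2=\frac17-1-\frac87=-2$ and $\ell\geq4$, which gives (B).

\textbf{Case (2).} All $k_i$ equal $1$. Then $\dv(\eta)=0$. Since $\eta$ is holomorphic on $S$, the surface $Z$ has Du Val singularities, $p=1$, and $K_{Z'}^2=0$. A point of finite index $n$ is an $A_{n-1}$ singularity.

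Suppose that some index is infinite. By connectedness, every $D_i$ has an infinite index. Having degree less than $\frac12$, it is of type $(n_1,n_2,\infty)$ with $n_1,n_2$ finite and $n_1+n_2\geq5$. So each component contributes at least $3$ to $\ell$. If $D$ is irreducible, its point of infinite index is dihedral and contributes at least $3$ more. Thus $\ell\geq6$, and (C) holds.

Otherwise $D$ is irreducible and rational, and its type has three or four entries. If it has four and is not $(2,2,2,3)$, then $\ell\geq6$ and (C) holds. In the remaining cases (D) holds by \eqref{nu}.
\end{proof}

\section{Birationality for pairs with standard coefficients}

\begin{proof}[Proof of Theorem \ref{standard}]
By Example \ref{lines}, only the upper bound remains. We apply Proposition \ref{criterion} with $P_0=f^*H$ and $\mu=r+1$, as Lemma \ref{factor} allows. We need $\varepsilon$ and $w$ with $(r+1)(2/\varepsilon+\varepsilon/w)<5419$.

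If $r\leq42$, then \eqref{Hsquare} and Lemma \ref{curves} allow $\varepsilon=1/42$ and $w=1/42^2$. The expression is at most $43\cdot126=5418$.

Let $r\geq43$. By Proposition \ref{hodge}(4), we have $r\in\{44,48,50,54,60,66\}$. So $\varphi(r)\geq16$, and
\[
\nu\leq10-(\varphi(r)-12)p\leq22-\varphi(r).
\]
Thus $\nu\leq6$, and $\nu\leq2$ if $r=66$. A triangle in case (D) of Lemma \ref{list} has $\nu\geq8$. So that lemma gives $\sigma\geq\frac16$, and $\sigma\geq0.376$ if $r=66$.

We claim that $d_0\geq\frac1{24}$. Otherwise $B$ has type $(2,3,7)$, and so does $D$ by Remark \ref{restriction}. Then $42D^2=1/k_1$ is an integer, which gives $\sigma=\frac1{42}$, a contradiction.

Put $(\varepsilon,w)=(\frac1{39},\frac1{360})$ if $r\leq60$, and $(\varepsilon,w)=(\frac1{30},\frac1{180})$ if $r=66$. In both cases $H^2=\sigma/r\geq w$, and $2\varepsilon^2<w(\frac12-\varepsilon)$. A curve as in Lemma \ref{curves}(i) has $H\cdot C\geq\frac1{24}>\varepsilon$. A curve as in (ii) has $2(H\cdot C)^2\geq w(\frac12-H\cdot C)$ by the Hodge index theorem, so again $H\cdot C>\varepsilon$. Finally,
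\[
61\Big(78+\frac{360}{39}\Big)<5322,\qquad 67(60+6)=4422. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
The quotient, with its branch divisor, is a klt pair with standard coefficients and big log canonical divisor. The invariant $m$-canonical forms are the elements of the corresponding space $R_m$.
\end{proof}

\section{Birationality for pairs with reduced boundary}

In this section $\Delta$ is reduced. So $\Theta=0$, and $G$ acts freely on $V$ outside a finite set. This lets us use every nontrivial character in Proposition \ref{hodge}(3).

\begin{proposition}\label{rank}
Assume that $r\geq7$ and $H^2<\frac16$. Then
\[
r\leq13+\frac{10-\nu}p\leq22 .
\]
\end{proposition}

\begin{proof}
First we show that every component of $B$ is ramified. Otherwise some $\alpha(B_i)$ is a positive integer, and so $H\cdot B_i\leq H^2<\frac16$. Then $B=B_i$ is a triangle, and $D\to B$ has degree $r\geq7$. This contradicts Remark \ref{restriction}.

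Thus each $D_i$ is fixed pointwise by a nontrivial subgroup of $G$. So the faithful character $\chi$ occurs neither in $\bigoplus H^1(\widetilde D_i,\CC)$ nor in $\bigoplus\CC D_i$. The quotient $H^1(V^0)/H^1(S)$ is the space of homologically trivial divisors supported on $T$. It injects into $\bigoplus\CC D_i$, because the exceptional curves of $S\to Z$ are independent. With Proposition \ref{hodge}(2), we obtain $H^1(V)_\chi=0$.

Let $e_\psi$ be the multiplicity of $\psi$ in the equivariant Euler characteristic of $V$. The locus where $G$ acts freely contributes the same amount to each $e_\psi$. Each of the finitely many other orbits contributes $0$ or $1$ to $e_\psi$, and $0$ to $e_\chi$. So $e_\psi\geq e_\chi$. Since $V$ is connected and affine, $e_\psi=\dim H^2(V)_\psi-\dim H^1(V)_\psi$ for $\psi\neq1$. Therefore
\[
\dim H^2(V)_\psi\geq e_\psi\geq e_\chi=\dim H^2(V)_\chi\geq p\qquad\text{for all }\psi\neq1 .
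\]
Proposition \ref{hodge}(3) now gives $(r-1)p\leq10+12p-\nu$.
\end{proof}

We also need a refinement of Lemma \ref{factor}.

\begin{lemma}\label{refined}
Assume that $B$ is irreducible, that $\alpha(B)<1$, and that all indices of $B$ are at most $n<\infty$. Let $s\in H^0(X,kH)$ and $j=\lfloor k(1-\frac1n)\rfloor$. Then $s\omega^j\in R_{k+rj}$. In particular,
\[
\mu(K_Y+\Delta)\succeq f^*H\qquad\text{for }\mu=1+r\Big(1-\frac1n\Big).
\]
\end{lemma}

\begin{proof}
We have $A_E(s)\geq k\,a(E)\geq0$ for all $E$. So we only need to check that $s\omega^j$ is regular along each curve $E\not\subset\Delta$. This is clear if $a(E)\geq1$.

If $a(E)<1$, then $E\subset\Delta^+$. So $\alpha(E)>1$, and $\omega$ vanishes along $E$. In particular $E$ is not the strict transform of $B$. The difference $\alpha(E)-a(E)>0$ is the coefficient of $E$ in $\alpha(B)f^*B$, so $f(E)$ is a point of $B$. The pair is plt at this point, and $K_X+B$ has Cartier index at most $n$ there. Hence $a(E)\geq1/n$. The integer $\ord_E(s)$ is then at least $-k(1-\frac1n)$, and so at least $-j$.

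For the last statement, take $k$ sufficiently divisible and $s$ general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The statement on $W_0$ was proved in Example \ref{AL}. We show that $\Lambda_m$ is birational for $m\geq624$. By Remark \ref{threshold} we may assume that $1/v>30975$. Then Lemma \ref{factor} and \eqref{compare} give
\begin{equation}\label{small}
\frac{r(r+1)^2}\sigma>30975 .
\end{equation}
Since $\sigma\geq\frac1{42}$, we get $r\geq9$. By Proposition \ref{hodge} we have $r\leq66$, so $H^2<67^2/30975<\frac16$. Proposition \ref{rank} gives $r\leq22$, and then $\sigma<22\cdot23^2/30975<0.376$. So Lemma \ref{list} applies.

\textbf{Step 1.} We reduce to five types. If $D$ is a triangle in case (D), let $\Sigma\geq10$ be the sum of its three indices. Proposition \ref{rank} gives $r\leq25-\Sigma$. We set aside the types $(3,3,4)$, $(2,4,5)$, $(2,3,7)$, $(2,3,8)$ and $(2,2,2,3)$. For all other cases, Proposition \ref{rank} gives the following bounds, each of which contradicts \eqref{small}.
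\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|c|c|c}
\text{case}&\sigma\geq& r\leq& r(r+1)^2/\sigma\leq\\\hline
\text{(A)}&4/15&19&28500\\
\text{(B)}&9/28&20&27440\\
\text{(C)}&1/6&16&27744\\
\text{(D)},\ \Sigma=11&2/15&14&23625\\
\text{(D)},\ \Sigma=12,13&1/12&13&30576\\
\text{(D)},\ \Sigma\geq14&1/18&11&28512
\end{array}
\]

\textbf{Step 2.} We determine $r$ for the five remaining types. Proposition \ref{rank} and \eqref{small} leave these values.
\[
\begin{array}{c|c|c|c|c|c}
\text{type of }D&(2,2,2,3)&(3,3,4)&(2,4,5)&(2,3,8)&(2,3,7)\\\hline
\sigma&1/6&1/12&1/20&1/24&1/42\\
r&17&14,15&11,\dots,14&11,12&9,\dots,13
\end{array}
\]
The group $G$ acts on $D\cong\P^1$ and preserves indices. So it acts trivially, except possibly for $(3,3,4)$ with $r=14$, where it may act through an involution. In that case $\alpha(B)\leq\frac17$, and the indices of $B$ are at most $8$ by Remark \ref{restriction}.

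If $G$ acts trivially on $D$, then $B$ has the same type as $D$, and $\alpha(B)=1/r$. At a point of index $n$ on $B$, the form $\omega$ is a unit times $z_2^{1-r}(dz_1\wedge dz_2)^r$. Its invariance gives $r+q\equiv0\pmod n$, so $r$ is prime to $n$. Hence $r=14$ for $(3,3,4)$, $r=11$ for $(2,3,8)$, and $r\in\{11,13\}$ for $(2,4,5)$ and $(2,3,7)$.

\textbf{Step 3.} We treat all types except $(2,3,7)$. By Lemma \ref{refined} and \eqref{compare}, we have $1/v\leq\mu^2r/\sigma$. In four cases this contradicts $1/v>30975$.
\[
\begin{array}{c|c|c|c|c}
\text{type of }D& r& n&\mu&\mu^2r/\sigma<\\\hline
(2,2,2,3)&17&3&37/3&15516\\
(3,3,4)&14&8&53/4&29495\\
(2,3,8)&11&8&85/8&29804\\
(2,4,5)&11&5&49/5&21129
\end{array}
\]
For $(2,4,5)$ with $r=13$, we have $\mu=\frac{57}5$, $H^2=\frac1{260}$ and $d_0=\frac1{20}$. By Lemma \ref{curves}, almost every curve has $H\cdot C\geq\frac1{20}$. Since $\frac{57}5(40+13)<623$, Proposition \ref{criterion} shows that $\Lambda_m$ is birational for $m\geq624$.

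\textbf{Step 4.} Let $D$ have type $(2,3,7)$, with $r\in\{11,13\}$. We compute the ring
\[
\mathcal R=\bigoplus_{k\geq0}H^0(Z,k(K_Z+D)).
\]
Let $\operatorname{Diff}=\sum_x(1-1/n_x)\,x$. The local description of points of finite index gives exact residue sequences
\[
0\to\mathcal O_Z((k-1)(K_Z+D))\xrightarrow{\ \eta\ }\mathcal O_Z(k(K_Z+D))\to\mathcal O_D(\lfloor k(K_D+\operatorname{Diff})\rfloor)\to0 .
\]
We have $K_Z\sim0$, and $D$ is ample. So the first sheaf has no $H^1$ for $k\geq2$, by Kawamata--Viehweg vanishing. The same holds for $k=1$ by Proposition \ref{hodge}(2). Thus $\mathcal R/(\eta)$ is the classical canonical ring of the $(2,3,7)$ orbifold \cite{Mi}, namely
\[
\CC[x_6,x_{14},x_{21}]/(x_{21}^2+x_{14}^3+x_6^7),\qquad\deg x_k=k .
\]
The group $G$ acts trivially on this ring, so the $x_k$ lift to invariant elements, which lie in $H^0(X,kH)$. It follows that $\mathcal R=\CC[\eta,x_6,x_{14},x_{21}]/(F)$, where $F$ has degree $42$ and reduces to the above relation modulo $\eta$. So $F$ is invariant, and it is a polynomial in the $x_k$ and $\omega=\eta^r$.

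The polynomial $F$ must involve $\omega$. Otherwise the chart $\eta\neq0$ of $Z$ would be the surface $x_{21}^2+x_{14}^3+x_6^7=0$, whose singularity is not Du Val. None of $29,16,3$ is a non-negative integral combination of $6,14,21$. So $r\neq13$. For $r=11$, the only such expression for one of $31,20,9$ is $20=6+14$. After rescaling $\omega$, we get
\[
\bigoplus_kH^0(X,kH)=\mathcal R^G=\CC[\omega,x_6,x_{14},x_{21}]/(x_{21}^2+x_{14}^3+x_6^7+\omega^2x_6x_{14}).
\]
By Lemma \ref{refined} with $n=7$, we have
\[
y=x_{21}\omega^{18}\in R_{219},\quad x=x_{14}\omega^{12}\in R_{146},\quad z=x_6\omega^5\in R_{61},\quad t=\omega\in R_{11}.
\]
Multiplying the relation by $\omega^{36}$ gives $y^2+x^3+z^7t+xzt^{21}=0$. So these four forms generate a copy of the ring $\mathcal A$ of Example \ref{AL}. It agrees with $\mathcal R^G$ after inverting $\omega$, so its function field is $\CC(Y)$. Each generator has a factor $\omega$, and $\alpha(E)>0$ for all $E$. Hence $\mathcal A_m$ defines a subsystem of $\Lambda_m$. By Example \ref{AL}, it is birational for all $m\geq624$.
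\end{proof}

\begin{proof}[Proof of Corollary \ref{open}]
Apply the preceding proof to a simple normal crossing compactification $(Y,\Delta)$. For optimality, take the smooth locus of $W_0$. Since $W_0$ is klt, its logarithmic $m$-canonical forms are the sections of $mK_{W_0}$.
\end{proof}

The arguments above use Hodge theory and vanishing theorems. A uniform birationality bound also exists in positive characteristic \cite{Das}, which suggests the first of two questions.

\begin{question}
Do the bounds $624$ and $5420$ hold in every characteristic?
\end{question}

For curves with standard coefficients the optimal bound is $86=2\cdot42+2$, and for surfaces it is $5420=3\cdot1806+2$. Let $s_0=2$ and $s_{i+1}=s_i(s_i-1)+1$ be Sylvester's sequence. Koll\'ar's hyperplane arrangements show that in dimension $n$ the bound is at least $(n+1)(s_{n+2}-1)+2$.

\begin{question}
Is $(n+1)(s_{n+2}-1)+2$ the optimal birationality bound for $n$-dimensional stable pairs with standard coefficients?
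\end{question}

\bigskip
\noindent\textbf{Note on the proof of Proposition \ref{criterion}.} The paragraph beginning ``We check that $E_i\not\subset\Supp N$'' should be omitted. Its opening assertion is neither established for all pairs of points nor used. The remaining paragraphs form the complete proof, and they allow the $E_i$ to be components of $N$ and of $\Gamma$.

\end{document}
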